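# Deligne's conjecture on counting tame local systems on a curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count the irreducible ℓ-adic local systems on a curve over a finite field that have prescribed tame local monodromy and are fixed by the $m$-th power of Frobenius. We prove that this number is given by a Lefschetz-type formula in $m$, even after division by the number of points of the Jacobian. The rank, eigenvalues, Jordan blocks and characteristic are arbitrary.

## 1. Introduction

Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $\mathbb F_q$, and let $S$ be a finite set of closed points. Write $\bar X,\bar S$ for their base changes to $\bar{\mathbb F}_q$. Fix $\ell\nmid q$ and an isomorphism $\bar{\mathbb Q}_\ell\simeq\mathbb C$.

Let $\mathcal R=(\mathcal R_x)_{x\in\bar S}$ be a Frobenius-stable family of tame local systems of rank $n_0$ on the punctured discs. Let $N_{\mathcal R}(m)$ be the number of isomorphism classes of irreducible local systems of rank $n_0$ on $\bar X-\bar S$ that have local monodromy $\mathcal R$ and are fixed by $\mathrm{Frob}^m$.

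**Theorem 1.** *There are finitely many $q$-Weil integers $\gamma$ and integers $c_\gamma$ such that*
$$N_{\mathcal R}(m)=|\mathrm{Pic}^0_X(\mathbb F_{q^m})|\,\sum_\gamma c_\gamma\gamma^m\qquad\text{for all }m\ge1.$$

The existence of a Lefschetz-type formula is Deligne's Conjecture 2.15(i) in [De]. The divisibility by the Picard factor is his Conjecture 6.3. The proof also gives a recursion on the rank (Theorem 12). We do not treat wild ramification or the other parts of Conjecture 2.15.

**Previous results.** A Lefschetz-type formula was known in the following cases.

- No ramification: Drinfeld [Dr] in rank 2, and Yu [Y1] in every rank.
- Principal unipotent monodromy: Deligne–Flicker [DF] for at least two places, and Flicker [Fl] for one place in rank 2.
- Semisimple monodromy with *generic* eigenvalues, so that irreducibility is automatic: Arinkin (see [De]) in the split case, and Yu [Y2] in the regular case.
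- Arbitrary tame monodromy in rank 2: Yu [Y3], with a restriction in characteristic 2.

To my knowledge, the general tame case was open in every rank at least 3.

**Method.** In her work on stability in depth zero, Mœglin [Mo] lifts class functions from finite reductive groups to parahoric subgroups. She then localises them at the semisimple part of a Jordan decomposition, which leaves only Green functions on centralisers. In §3 we apply this idea to automorphism groups of vector bundles. It separates the eigenvalues of the monodromy from a unipotent count due to Schiffmann and Mellit.

For non-generic eigenvalues, the main obstacle is the ramified continuous spectrum. We compute its contribution in §§4–5 by triangularising the intertwining operators. The answer is a sum over trees, as in Yu's unramified calculation [Y1], and it has denominators. In §6 we remove them by deforming this sum to a series with integral coefficients.

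## 2. Generating series

### 2.1. Types

After adding a point with trivial monodromy, we may assume $S\neq\emptyset$. Consider pairs $\zeta=(x,\xi)$, where $x\in\bar S$ and $\xi$ is a finite-order character of tame inertia $\varprojlim\mathbb F_{q^k}^\times$. Frobenius induces a permutation $\varphi$ of these pairs, which raises $\xi$ to the $q$-th power. Fix a finite $\varphi$-stable set $\Xi$ of pairs containing the eigenvalues of $\mathcal R$.

Put $\mathcal I=\Xi\times\{1,\dots,n_0\}$. Let $D$ be the monoid of $d\in\mathbb N^{\mathcal I}$ for which $\sum_{i\text{ over }x}d_i$ is independent of $x$. This sum is the *rank* $|d|$. We discard terms of rank greater than $n_0$ throughout. Put
$$\xi^d=\prod_i\xi_i^{d_i},\qquad \chi(d,d')=(2-2g-|\bar S|)\,|d||d'|+\sum_i d_id_i'.$$
Note that $\chi(d,d)$ is even.

A tame local system $\mathcal L$ with eigenvalues in $\Xi$ has a *type* $\nu\in D$, where $\nu_{\zeta,j}$ is the number of Jordan blocks with eigenvalue $\zeta$ and size at least $j$. We have $\xi^\nu=1$ by [De, 2.10]. The Grothendieck–Ogg–Shafarevich formula gives
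$$\chi(\nu,\nu')=\chi\big(\bar X,j_*(\mathcal L\otimes\mathcal L'^\vee)\big).$$
Let $C_m(\nu)$ be the number of $\varphi^m$-fixed irreducible local systems of type $\nu$.

Write $D_m$ for the fixed points of $\varphi^m$. For $e\in D_{km}$ put $\operatorname{tr}e=\sum_{j<k}\varphi^{jm}e\in D_m$.

Regard $d\in D_m$ as a function on $\mathcal I\sqcup\bar S$, with value $|d|$ on $\bar S$. Put $\varepsilon_m(d)=(-1)^{\sum_o d_o}$, where $o$ runs over the $\varphi^m$-orbits. This is the signature of $\varphi^m$ on the set having $d_i$ points over each $i\in\mathcal I\sqcup\bar S$.

**Lemma 2.** *For $e\in D_{km}$,*
$$\varepsilon_m(\operatorname{tr}e)=\varepsilon_{km}(e)\cdot\begin{cases}1&k\text{ odd},\\(-1)^{\chi(e,\varphi^{km/2}e)}&k\text{ even}.\end{cases}$$

*Proof.* We may take $m=1$. On an orbit of length $s$, the function $e$ has period $h=\gcd(s,k)$. Let $E$ be the sum of $h$ consecutive values. The orbit contributes $(k/h)E$ to the exponent of $\varepsilon_1(\operatorname{tr}e)$, and $E$ to that of $\varepsilon_k(e)$. This settles odd $k$.

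Let $k$ be even. If $k/h$ is even, then $s/h$ is odd and $\varphi^{k/2}$ fixes $e$ on the orbit. The contribution to $\chi$ is then $E$ modulo 2. If $k/h$ is odd, then $\varphi^{k/2}$ is a fixed-point-free involution of $\mathbb Z/h$, and the contribution is even. ∎

### 2.2. Integral series

A *Lefschetz series* is a function $m\mapsto\sum c_\gamma\gamma^m$, where the $\gamma$ are $q$-Weil numbers, $c_\gamma\in\mathbb Z$, and $\sum|c_\gamma||\gamma|^\eta<\infty$ for all $\eta>0$. These functions form a ring. If $\alpha$ is a Weil number with $|\alpha|>1$, then $1-\alpha^m$ is a unit in this ring.

**Lemma 3.** *An integer-valued Lefschetz series is a finite sum, and its $\gamma$ are algebraic integers.*

*Proof.* The function $\sum c_\gamma\gamma z/(1-\gamma z)$ is meromorphic on $\mathbb C$ and has integer Taylor coefficients. It is rational by É. Borel's theorem. Its inverse poles are algebraic integers by Fatou's lemma. ∎

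A *series* on $D$ is a family $f_m=\sum_{d\in D_m}f_m(d)x^d$, indexed by $m\geq 1$, with $f_m(d)=f_m(\varphi d)\in\mathbb C((t))$. Series are multiplied separately for each $m$. Put
$$(\psi_kf)_m=\sum_{e\in D_{km}}f_{km}(e)\big|_{t\mapsto t^k}\,x^{\operatorname{tr}e},\qquad \operatorname{Exp}f=\exp\sum_{k\ge1}\frac{\psi_kf}{k}.$$
Let Log be the inverse of Exp. We use the same definitions for other finitely generated graded monoids with a finite-order action of $\varphi$.

Call $f$ *integral* if
$$f_m(d)=\sum_j\operatorname{str}(\mathsf F^m\mid V_{d,j})\,t^j.$$
Here the $V_{d,j}$ are super vector spaces, zero for $j\ll0$, and $\mathsf F:V_{d,j}\xrightarrow{\sim}V_{\varphi d,j}$. On the sum over each orbit, $\mathsf F$ must be diagonalisable, with Weil eigenvalues satisfying the summability condition above.

The series $\operatorname{Exp}f$ is attached to $\operatorname{Sym}V$. Hence integrality is preserved by sums, products and Exp, and also by Log (by induction on the grading). It is preserved by multiplying $f_m(d)$ by $\varepsilon_m(d)$, or by a $\varphi$-invariant power of $t$. Pushforward along an equivariant homomorphism with finite fibres preserves integrality and commutes with Exp.

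If the coefficients of $f$ are Laurent polynomials in $t$, then
$$\lim_{t\to1}(1-t)\log\operatorname{Exp}\frac f{1-t}=\sum_{k\geq1}\frac{\psi_k(f|_{t=1})}{k^2}.\tag{1}$$
The right side determines $f|_{t=1}$, by induction on the rank.

From now on we often write formulas for $m=1$ only. The general case is obtained by replacing $(q,\varphi)$ with $(q^m,\varphi^m)$.

## 3. Counting bundles

### 3.1. Localisation

Let $F=\mathbb F_q(X)$, let $\mathbb A$ be its ring of adèles, and let $K=\prod_v GL_n(\mathcal O_v)$. An orbit $o\subset\mathcal I$ lies over a place $v\in S$. It determines a field $k_o=\mathbb F_{q^{|o|}}\supset k_v$ and a character $\xi_o$ of $k_o^\times$. For $d\in D_1$ of rank $n$, use Lusztig induction to define
$$f_d=\bigotimes_{v\in S}R_{L_v}^{GL_n(k_v)}\Big(\bigotimes_{o|v}\xi_o\circ\det\Big),\qquad L_v=\prod_{o|v}GL_{d_o}(k_o).$$

We use three standard facts from the character theory of finite general linear groups [DM].

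- The function $\varepsilon_1(d)f_d$ is the character of a representation $\rho_d$. It is Harish-Chandra induced from the semisimple characters attached to the pairs $(\xi_o,d_o)$.
- The Harish-Chandra restriction of $\rho_d$ to $GL_{n'}\times GL_{n''}$ is $\bigoplus\rho_{d'}\otimes\rho_{d''}$, summed over $d'+d''=d$ in $D_1$ with these ranks.
- The scalars $\mathbb F_q^\times$ act by $\xi^d$.

We inflate $\rho_d$ to $K$. The automorphisms of a rank $n$ bundle $E$ act on $\rho_d$ through the fibres at $S$.

Write $E\ge0$ if all Harder–Narasimhan slopes of $E$ are nonnegative. Define a series $G$ by
$$G_1(d)=\sum_{E\ge0,\ \operatorname{rk}E=|d|}\frac{t^{\deg E}}{|\operatorname{Aut}E|}\sum_{h\in\operatorname{Aut}E}f_d(h).$$
Define $U$ in the same way, using only unipotent $h$.

**Proposition 4.** *We have $(\operatorname{Log}G)_m(d)=(q^m-1)(\operatorname{Log}U)_m(d)$ if $\xi^d=1$, and $(\operatorname{Log}G)_m(d)=0$ otherwise.*

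*Proof.* Let $h=su$ be the Jordan decomposition. The element $s$ splits $E$ into summands indexed by the closed points $a$ of $\mathbb G_m$. Each summand is the pushforward of a bundle on $X\otimes\mathbb F_q(a)$ with a unipotent automorphism $u_a$. The character formula for Lusztig induction [DM, 12.2] reads
$$f_d(su)=\sum_{\sum_a\operatorname{tr}e_a=d}\ \prod_a\xi^{e_a}(a)\,f_{e_a}(u_a),\qquad e_a\in D_{\deg a}.$$
Indeed, the classes of $\prod L_v$ conjugate to $s$ correspond to the equivariant ways of distributing the eigenvalues of $s$ among the elements of $\mathcal I$. Hence
$$G_1=\prod_a\ \sum_{e\in D_{\deg a}}\xi^e(a)\,U_{\deg a}(e)\big|_{t\mapsto t^{\deg a}}\,x^{\operatorname{tr}e}.$$
Take logarithms and substitute $\log U=\sum_j\psi_j(\operatorname{Log}U)/j$. This gives
$$\log G_1=\sum_{k\geq1}\frac1k\sum_{e\in D_k}\Big(\sum_{a\in\mathbb F_{q^k}^\times}\xi^e(a)\Big)(\operatorname{Log}U)_k(e)\big|_{t\mapsto t^k}\,x^{\operatorname{tr}e}.$$
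Orthogonality of characters finishes the proof. ∎

Put $c=2g+|\bar S|$. If the slopes of $E$ have a gap greater than $c$, then $E$ splits there as $E'\oplus E''$. Moreover $\operatorname{Hom}(E'',E')$ surjects onto the corresponding Hom of the fibres at $S$. Therefore
$$\dim\rho_d^{\operatorname{Aut}E}=\sum_{d'+d''=d}\dim\rho_{d'}^{\operatorname{Aut}E'}\cdot\dim\rho_{d''}^{\operatorname{Aut}E''}.\tag{2}$$

### 3.2. The unipotent count

**Proposition 5.** *The series $U$ is integral. The coefficient of $t^\delta$ in $(\operatorname{Log}U)_m(d)$ is independent of $\delta$ for $\delta\ge c|d|^2$.*

*Proof.* For a nilpotent endomorphism $\theta$ of a $k_v$-vector space, let $H_\theta$ be the symmetric function counting $\theta$-stable flags. Let
$$\Omega_\lambda(t)=\sum t^{\deg E}/|\operatorname{Aut}(E,\theta)|,$$
summed over $E\ge0$ with a nilpotent endomorphism of generic type $\lambda$.

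Mellit's factorisation theorem [Me1, §5], after dualising bundles, says the following. Inserting $\prod_vH_{\theta(v)}[X_v]$ in this sum multiplies it by $\prod_v\tilde H_\lambda[X_v;q^{\deg v},t^{\deg v}]$, a product of modified Macdonald polynomials. Green functions are the pairings of $H_\theta$ with power sums. So
$$U_1(d)=\sum_{\lambda\vdash|d|}\Omega_\lambda(t)\prod_{v\in S}\Big\langle\tilde H_\lambda(q^{\deg v},t^{\deg v}),\ \prod_{o|v}p_{[k_o:k_v]}\circ h_{d_o}\Big\rangle.\tag{3}$$

*Integrality.* Each coefficient of $\Omega_\lambda$ counts the points of a finite-type quotient stack by some $GL_N$. As a function of $m$, it is therefore a Lefschetz series.

By Haiman's theorem, $\tilde H_\lambda$ is the character of a bigraded representation of the symmetric group. For each $x\in\bar S$, take its invariants under the Young subgroup given by $(d_i)_{i\text{ over }x}$. Tensor these spaces over $x$. Let $\mathsf F$ act by the permutation $\varphi$, multiplied by $q$ raised to the first grading. Its graded trace is the product in (3), and the same holds for every $m$. So $U$ is integral.

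*Independence of the degree.* By [Sc] and [Me2, §§3–4], each coefficient of $\Omega_\lambda$ is a universal Laurent polynomial in $q$ and the Weil numbers of $X$, divided by factors $q^k-1$. By (3), the coefficients of $(\operatorname{Log}U)_1(d)$ have the same form. The universal expressions depend only on $g$, $d$ and the map of $\varphi$-sets $\mathcal I\to\bar S$.

Write $d=hd_0$ with $d_0$ primitive, and choose an odd prime not dividing $h$. Let $q\equiv1\pmod h$ run through large powers of this prime. The Weil numbers of genus $g$ curves over these fields are Zariski dense, by equidistribution [KS, Ch. 9–10]. It therefore suffices to treat these curves. They have closed points of the required degrees, and we may choose the characters $\xi_i$ freely.

We claim that there is an equivariant choice with the following properties:

- the $\xi_i$ over each $x$ are distinct;
- $\xi^d=1$;
- $\xi^e\ne1$ whenever $0<e<d$.

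The equivariant choices form the group $\prod_o\mathbb Z/(q^{|o|}-1)$, and $\xi^{d_0}$ maps it onto a cyclic group of order $q-1$. Fix a fibre on which $\xi^{d_0}$ has order $h$. It suffices to show that, for $e\in\mathbb Z^{\mathcal I}$ not proportional to $d$, the number of values of $\xi^e$ on this fibre tends to infinity with $q$.

Suppose first that $e$ is nonconstant on an orbit of length $s$. The norm-one subgroup of that factor is cyclic of order $1+q+\dots+q^{s-1}$, and $\xi^e$ multiplies it by $\sum e_jq^j$. The second polynomial is not divisible by the first, so the image grows. If $e$ is invariant, vary the norms along an integer vector orthogonal to $d_0$ but not to $e$. This proves the claim.

For such generic characters we follow the argument of Arinkin and Deligne [De]. By Proposition 4, $G_1(d)=(q-1)(\operatorname{Log}U)_1(d)$. Every $\rho_d$-isotypic function on $GL_n(F)\backslash GL_n(\mathbb A)$ is cuspidal, because $\mathbb F_q^\times$ acts nontrivially on each $\rho_{d'}$ with $0<d'<d$. By (2), these functions are supported on bundles with no gap greater than $c$. For $\delta\ge cn^2$, the coefficient of $t^\delta$ in $\varepsilon_1(d)G_1(d)$ is thus the multiplicity of $\rho_d$ in the cusp forms of degree $\delta$.

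A cuspidal representation containing $\rho_d$ is not fixed by any nontrivial character of the degree. Otherwise its local system [La] would be geometrically reducible, and a summand would give $0<e<d$ with $\xi^e=1$. Each class of cuspidal representations up to such twists therefore contributes equally in all degrees. ∎

Propositions 4 and 5 show that
$$A:=\big[(1-t)\operatorname{Log}G\big]_{t=1}\quad\text{is a well-defined integral series.}\tag{4}$$

### 3.3. Truncation

Fix $n$. Let $T$ be a strictly concave function on $\{0,\dots,n\}$ vanishing at both ends. Write $E\le T$ if every subbundle $E'$ satisfies
$$\deg E'-\tfrac{\operatorname{rk}E'}{n}\deg E\le T(\operatorname{rk}E').$$
Put
$$J(T)=\sum_{|d|=n}x^d\sum_{E\le T,\ 0\le\deg E<n}\dim\rho_d^{\operatorname{Aut}E}.$$

Average $J(\tau T)$ against a fixed smooth, compactly supported probability density in $T$. We will see that, as $\tau\to\infty$, the result is a polynomial in $\tau$ plus $o(1)$. Denote the constant term of this polynomial by $\mathrm{CT}(J)$.

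For $n=n_1+\dots+n_r$, put $\Lambda=\mathbb Z^r/\mathbb Z(n_1,\dots,n_r)$. For $H\in\Lambda$ and $I\subset\{1,\dots,r\}$, put
$$n_I=\sum_{i\in I}n_i,\qquad H_I=\sum_{i\in I}H_i-\frac{n_I}n\sum_iH_i.$$
Given numbers $y_I$ indexed by the proper nonempty subsets, let $\mathcal P(T,y)$ be defined by $H_I\le T(n_I)+y_I$ for all $I$.

For small $y$ this is a simple polytope, with faces indexed by chains of subsets. By the Brianchon–Gram formula, its indicator function is an alternating sum over chains. The $n_I$ in a chain are distinct, so the average of this indicator over $T$ is smooth in $H$. Poisson summation then gives the following statement.

**(P)** Sum a character over the points of $\mathcal P(\tau T,y)$ in a coset of a subgroup of $\Lambda$, and average over $T$. If the character is nontrivial on the subgroup, the result is $O(\tau^{-\infty})$. Otherwise it is the value of the character times the density of the subgroup times the average volume of the slice, up to $O(\tau^{-\infty})$. This is uniform in the coset and in $|y|\le\eta\tau$, for small $\eta>0$.

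**Proposition 6.** *$\mathrm{CT}(J)/n$ is the rank $n$ part of $\lim_{t\to1}(1-t)\log(\varepsilon G)_1$.*

*Proof.* Harder–Narasimhan types $\alpha$ form a commutative monoid under direct sum. Let $s(\alpha)$ be the sum of $x^d\dim\rho_d^{\operatorname{Aut}E}$ over all $d$ and all $E$ of type $\alpha$. Define $b$ by
$$\log\sum_\alpha s(\alpha)[\alpha]=\sum_\alpha b(\alpha)[\alpha].$$
By (2), $b(\alpha)=0$ if $\alpha$ has a gap greater than $c$. Let $b(n,\delta)$ be the finite sum of the $b(\alpha)$ of rank $n$ and degree $\delta$. Tensoring with a line bundle of degree one shows that it has period $n$ in $\delta$. The limit in the statement is therefore $\frac1n\sum_{\delta\bmod n}b(n,\delta)$.

Let $\tau$ be large. An interior maximum of the polygon of $\alpha_1\oplus\dots\oplus\alpha_r$ minus $\tau T$ can occur only at a gap greater than $c$. Such a gap cannot split an $\alpha_i$ with $b(\alpha_i)\ne0$. Hence
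$$J(\tau T)=\sum_r\frac1{r!}\sum_{n_1+\dots+n_r=n}\ \sum_{H\in\mathcal P(\tau T,0)}\prod_ib(n_i,H_i).$$
By (P), the $r$-th term averages to a multiple of $\tau^{r-1}$ plus $o(1)$. Only $r=1$ contributes to the constant term. ∎

## 4. Intertwining operators

### 4.1. Local calculation

"Twisting by $z=q^{-s}$" means twisting by $|\det|^s$. An orbit $o\subset\Xi$ over $v$ determines, up to twist, a unitary depth-zero supercuspidal representation. On inertia, its parameter is the sum of the conjugates of $\xi_o$ [BH].

We use the standard equivalence [BK] between representations built from these supercuspidals and modules over tensor products of affine Hecke algebras. There is one tensor factor for each $o$. It has parameter $\mathbf q=q^{|o|}$ and generators $\mathsf T_i,\theta_i^{\pm1}$, with
$$(\mathsf T_i-\mathbf q)(\mathsf T_i+1)=0,\qquad \mathsf T_i\theta_i\mathsf T_i=\mathbf q\theta_{i+1}.$$
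The equivalence has the following properties.

- Parabolic induction $\times$ becomes induction of modules. The compact picture becomes induction for the finite Hecke algebras.
- Twisting by $z$ multiplies the $\theta_i$ by $z^{|o|}$.
- $\operatorname{Hom}_K(\rho_d,\cdot)$ becomes the image of $e_d$, the idempotent of the character $\mathsf T_i\mapsto\mathbf q$ of the Young subalgebra given by $d$.
- The Speh representation made from $a$ copies of a unitary generalised Steinberg representation of length $b$ becomes a module $R(u)$ with $|u|=1$.

Here $R$ is the rectangle with $a$ columns and $b$ rows. The module $R(u)$ has a basis of standard tableaux [Ra]. The element $\theta_i$ acts by $u\mathbf q^{c(\beta)}$, where $\beta$ is the box containing $i$. The content $c(\beta)$ is column minus row, shifted to have mean zero.

The space $e_dR(u)$ has a basis $v_Y$, independent of $u$, indexed by the semistandard tableaux $Y$ of weight $d$. Each $v_Y$ is an eigenvector for the functions of $\theta$ invariant under the Young subgroup. Below, "tableau" means a semistandard tableau with entries at most $n_0$. The *top* tableau $Y^0$ has every entry in row $j$ equal to $j$.

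Put $\gamma(x)=(\mathbf q-x)/(1-x)$ and
$$\Phi_i=\mathsf T_i+\frac{\mathbf q-1}{\theta_i/\theta_{i+1}-1}.$$
The $\Phi_i$ satisfy the braid relations and permute the $\theta_j$. Moreover
$$\Phi_i^2=\gamma(\theta_i/\theta_{i+1})\gamma(\theta_{i+1}/\theta_i),\qquad e_d\Phi_i=e_d\,\gamma(\theta_{i+1}/\theta_i),\tag{5}$$
where the second identity holds when the reflection $i$ lies in the Young subgroup.

Consider $R_1(u_1)\times\dots\times R_N(u_N)$ with generic $u_i$. Let $\mathbf Y=(Y_i)$ be a tuple of tableaux of total weight $d$. List the entries of each $Y_i$ in increasing order and concatenate the lists. Let $w$ be the shortest permutation sorting the result. Put
$$b_{\mathbf Y}=e_d\mathsf T_w\otimes\bigotimes_i v_{Y_i},\qquad b'_{\mathbf Y}=e_d\Phi_w\otimes\bigotimes_i v_{Y_i}.$$
The poles of $\Phi_w$ involve only $\theta$'s from different factors, so $b'_{\mathbf Y}$ is defined.

Let $\mathcal A$ be the intertwiner exchanging factors $i$ and $i+1$. It is right multiplication by $\Phi_{w_0}$, where $w_0$ is the block transposition.

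**Lemma 7.** *The $b_{\mathbf Y}$ form a basis of the image of $e_d$, independent of the $u_i$. The passage to the $b'_{\mathbf Y}$ is unitriangular with respect to the length of $w$. The operator $\mathcal A$ sends $b'_{\mathbf Y}$ to the corresponding vector of the exchanged product, multiplied by*
$$\prod_{\beta\in R_i,\ \beta'\in R_{i+1}}\begin{cases}1&Y_i(\beta)<Y_{i+1}(\beta'),\\ \gamma(x)&Y_i(\beta)=Y_{i+1}(\beta'),\\ \gamma(x)\gamma(1/x)&Y_i(\beta)>Y_{i+1}(\beta'),\end{cases}\qquad x=\frac{u_i}{u_{i+1}}\mathbf q^{c(\beta)-c(\beta')}.\tag{6}$$

*Proof.* The first assertion is Mackey's formula. The second holds because $\Phi_w-\mathsf T_w$ involves only the $\mathsf T_{w'}$ with $w'<w$.

For the third, $\Phi_w\Phi_{w_0}$ equals $\Phi_{ww_0}$ times one factor $\gamma(x)\gamma(1/x)$ for each pair inverted twice. These are the pairs in the last line of (6). Next write $ww_0=w_1w_2$, where $w_2$ sorts the exchanged tuple and $w_1$ lies in the Young subgroup. The lengths add, and $w_1$ inverts exactly the pairs in the middle line. Apply the second identity of (5). The resulting function of $\theta$ is invariant under the Young subgroup of each factor, so it acts by the stated scalar. ∎

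On two top tableaux, (6) factors over pairs of columns. Use $\gamma(1/x)=\mathbf q/\gamma(\mathbf qx)$. For columns of lengths $b,b'$ whose centres have parameter ratio $u$, the factor telescopes to a constant times
$$\prod_{j=1}^{\min(b,b')}\gamma\big(u\,\mathbf q^{\,j-(b+b')/2}\big).\tag{7}$$
Up to a constant, this is the Rankin–Selberg ratio $L(s)/L(s+1)$ for the two generalised Steinberg representations.

Let $\tilde{\mathcal A}$ be $\mathcal A$ divided by its value on the top tableaux. For two rectangles the top weight space is a line, so $\tilde{\mathcal A}$ sends the top vector $b_{\mathbf Y}$ to the top vector.

The operator $\tilde{\mathcal A}$ is regular and invertible when $|u_i/u_{i+1}|=1$. Indeed, both products are then irreducible [Be]. The leading Laurent coefficient of $\tilde{\mathcal A}$ is therefore an isomorphism. It does not kill the top vector, so it occurs in order zero.

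Let $\lambda_{Y,Y'}(u)$ be the scalar by which $\tilde{\mathcal A}$ acts in the primed bases, where $u=u_i/u_{i+1}$. Formula (6) gives
$$\lambda_{Y,Y'}(u)\,\lambda_{Y',Y}(1/u)=1.\tag{8}$$
Let $\omega(Y,Y')$ be its winding number on a circle just inside $|u|=1$. Counting zeros and poles in (6) gives
$$\omega(Y,Y')=B(Y^0,Y'^0)-B(Y,Y'),$$
where
$$\begin{aligned}B(Y,Y')={}&\#\{(\beta,\beta'):0<c(\beta)-c(\beta')\le1,\ Y(\beta)\ge Y'(\beta')\}\\&-\#\{(\beta,\beta'):-1<c(\beta)-c(\beta')\le0,\ Y(\beta)>Y'(\beta')\}.\end{aligned}\tag{9}$$

### 4.2. Global calculation

By Mœglin–Waldspurger [MW1], the discrete automorphic representations are the Speh representations $\Pi=(\pi,a)$, with $\pi$ unitary cuspidal. By Lafforgue [La], $\pi$ is everywhere tempered. Up to twist, it corresponds to a finite $\varphi$-orbit of irreducible local systems, compatibly with the local correspondence.

We identify the twist class of $\Pi$ with the orbit of pairs $(\mathcal L,a)$. The length $|\Pi|$ of this orbit is the number of twists fixing $\Pi$. Only tame $\mathcal L$ with eigenvalues in $\Xi$ will occur. Let $\nu_\Pi$ be the sum of the types of the $\mathcal L$ in the orbit.

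At $o\ni\zeta$, the module of $\Pi$ is a product of rectangles. There is one rectangle with $a$ columns and $b$ rows for each Jordan block of size $b$ and eigenvalue $\zeta$ in these $\mathcal L$.

**Lemma 8.** *The global intertwining operator $\Pi z_1\times\Pi'z_2\to\Pi'z_2\times\Pi z_1$ is a scalar $r_{\Pi,\Pi'}(z_1/z_2)$ times the corresponding product of operators $\tilde{\mathcal A}$. The scalar has no zero or pole on the unit circle, and its winding number is*
$$\omega(\Pi,\Pi')=-\chi(\nu_\Pi,\nu_{\Pi'})\min(a,a')+|\Pi|\,\delta_{\Pi,\Pi'},$$
*where $\delta$ compares twist classes. For $\Pi=\Pi'$ and $z_1=z_2$, the operator is $-1$.*

*Proof.* For two supercuspidals, the standard local operator is a rational scalar multiple of $\mathcal A$. As functions of $z=z_1/z_2\in\mathbb C^\times$, both operators are nowhere zero. Both have simple poles exactly where the twisted supercuspidals are isomorphic. At $z=0$ the standard operator becomes the invertible intertwiner of the finite groups, and $\mathcal A$ is also regular and invertible there. The multiple is therefore constant. By multiplicativity and functoriality, the same holds in general, with one constant for each pair of supercuspidal factors.

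Now (7) and the Gindikin–Karpelevich formula give
$$r_{\Pi,\Pi'}(z)=\prod_{k=1}^a\prod_{k'=1}^{a'}r_{\pi,\pi'}\big(zq^{k-k'-(a-a')/2}\big),\qquad r_{\pi,\pi'}(z)=\mathrm{const}\cdot\frac{L(z,\pi\times\pi'^\vee)}{L(z/q,\pi\times\pi'^\vee)},$$
with complete $L$-functions. The global operator is unitary on $|z|=1$, so this scalar has no zero or pole there.

By the purity theorems of Deligne and Lafforgue, $L(z)$ is the alternating product of the characteristic polynomials of three cohomology groups $H^i$, pure of weight $i$. Put $e=k-k'-(a-a')/2$. On a circle just inside $|z|=1$, an eigenvalue on $H^i$ contributes $(-1)^{i+1}$ for each $(k,k')$ with $0<e+i/2\le1$. There are $\min(a,a')$ such pairs for $i=1,2$, and $\min(a,a')-\delta_{a,a'}$ for $i=0$. Finally, $\dim H^0$ is $|\Pi|$ if $\pi'$ is a twist of $\pi$, and $0$ otherwise. This gives the winding number.

On $\Pi\times\Pi$, the product of the $\tilde{\mathcal A}$ is scalar by irreducibility and fixes the top vector. It remains to show that $r_{\Pi,\Pi}(1)=-1$.

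For $a=1$ we use the argument of Keys and Shahidi. The Whittaker coefficient of the Eisenstein series is a product of entire nonvanishing local functionals divided by a partial $L(1+s,\pi\times\pi^\vee)$. It therefore vanishes to order exactly one at $s=0$. The functional equation $s\mapsto-s$ forces the value $-1$.

In general, use $r_{\pi,\pi}(z)r_{\pi,\pi}(1/z)=1$. For $k\ne k'$, the factors $(k,k')$ and $(k',k)$ together tend to $(-1)^{j}$ as $z\to1$, where $j$ is the order of $r_{\pi,\pi}$ at $q^{-|k-k'|}$. This order is $-1$ if $|k-k'|=1$, and $0$ otherwise. So $r_{\Pi,\Pi}(1)=(-1)^a(-1)^{a-1}=-1$. ∎

## 5. The spectral count

Consider a sequence $\sigma_i=\Pi_i^{\times k_i}$, for $1\le i\le p$. A *filling* assigns a tableau to every rectangle of every $\sigma_i$, at every orbit $o\subset\Xi$. Its weight is an element of $D_1$.

Fix an order on rectangular shapes. At each $o$, order the rectangles first by shape, then by $i$, and then by a fixed order within $\sigma_i$. For $i<j$ put
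$$\omega_{ij}=k_ik_j\,\omega(\Pi_i,\Pi_j)+\sum_o|o|\sum\omega(Y,Y').$$
The inner sum is over pairs of rectangles at $o$, one from $\sigma_i$ and one from $\sigma_j$. The tableau $Y$ fills the earlier rectangle of the pair.

**Proposition 9.** *$\mathrm{CT}(J)/n$ is the rank $n$ part of*
$$\sum_{p\ge1}\frac1{p!}\sum_{(\Pi_i,k_i)}\prod_{i=1}^p\frac{(-1)^{k_i-1}}{|\Pi_i|\,k_i^2}\sum_{\text{fillings}}x^{\text{weight}}\sum_{\substack{\text{trees on}\\\{1,\dots,p\}}}\ \prod_{\text{edges }ij}\omega_{ij}.\tag{10}$$

*Proof.* **Step 1: the analytic input.** Fix $d$ and a central idèle $\mathbf a$ of degree one. The coefficient of $x^d$ in $J(T)$ is the trace of the indicator function $1_{\le T}$ on
$$\operatorname{Hom}_K\big(\rho_d,\,L^2(GL_n(F)\backslash GL_n(\mathbb A)/\mathbf a^{\mathbb Z})\big).$$
Deep in a cusp, a function of fixed level equals its constant term. So for $T$ sufficiently regular, $1_{\le T}$ is Arthur's truncation operator on this space.

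The space is a finite sum indexed by multisets $\{\Pi_1,\dots,\Pi_r\}$ of twist classes. Choose one representative, trivial on $\mathbf a$, in each class. For a given multiset we use the following notation.

- $\mathbb T=\{z\in(S^1)^r:\prod z_i^{n_i}=1\}$ is the dual of $\Lambda$, with its probability measure.
- $V=\operatorname{Hom}_K(\rho_d,\Pi_1\times\dots\times\Pi_r)$. Its inner product is the mean, over $H\in\Lambda$, of the integrals over the parts of multidegree $H$.
- $W$ is the group of maps $s:z\mapsto\upsilon\cdot wz$, where $w$ permutes equal $\Pi_i$ and each $\upsilon_i$ is a twist fixing $\Pi_i$.
- $M_s(z)$ is the unitary operator in the functional equation $E(f,z)=E(M_s(z)f,sz)$ of the Eisenstein series.
- For an ordering $Q$ of the factors, $M_Q(z)$ is the intertwiner to the reordered product.
- $c_Q(T,y;\mu)$ is the rational continuation of $\sum\mu^{-H}$, summed over the $H\in\Lambda$ with $H_I\le T(n_I)+y_I$ for all proper initial segments $I$ of $Q$.

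We quote two results. By the spectral decomposition [MW2, VI.2], the multiset contributes
$$\frac1{|W|}\int_{\mathbb T}\sum_f\|1_{\le T}E(f,z)\|^2\,dz,$$
where $f$ runs over an orthonormal basis of $V$. Arthur's asymptotic inner product formula ([Ar1]; for function fields, [LL, Ch. 5]) states that
$$\langle1_{\le T}E(f,z),E(f',z')\rangle\approx\sum_{s\in W}\sum_Qc_Q(T,0;z/sz')\,\big\langle M_Q(z)f,\ M_Q(sz')M_s(z')f'\big\rangle .$$
When $T$ is replaced by $\tau T$, the error is exponentially small in $\tau$, uniformly on $\mathbb T\times\mathbb T$.

We must therefore evaluate
$$\int_{\mathbb T}\Big[\sum_Qc_Q(\tau T,0;\mu)\,m_Q(z,\mu)\Big]_{\mu=z/sz}dz,\tag{11}$$
where
$$m_Q(z,\mu)=\operatorname{Tr}\big(M_s(z)^{-1}M_Q(z/\mu)^{-1}M_Q(z)\big).$$

**Step 2: lattice points.** The function $m_Q$ depends on $\mu$ only through the ratios $u_I=\mu_{Q(k)}/\mu_{Q(k+1)}$, where $I$ is the $k$-th initial segment of $Q$. If we set $u_I=1$ outside a subchain, the result depends only on that subchain. By inclusion–exclusion over chains, the $m_Q$ are thus the restrictions to coordinate subtori of one smooth function of all the $u_I$. Its Fourier expansion gives
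$$m_Q(z,\mu)=\sum_ya_y(z)\prod_{I\in Q}u_I^{-y_I},$$
where the $a_y$ and all their derivatives decrease rapidly in $y$.

The bracket in (11) is then $\sum_ya_y(z)\sum_Qc_Q(\tau T,y;\mu)$. By Brion's formula, the inner sum equals $\sum_{H\in\mathcal P(\tau T,y)}\mu^{-H}$ when $|y|\le\eta\tau$. For every $y$, it is the lattice sum of a virtual polytope, with bounded multiplicities and diameter $O(\tau+|y|)$. The terms with $|y|>\eta\tau$ are therefore negligible.

**Step 3: the constant term.** The integral $\int a_y(z)(z/sz)^{-H}dz$ is $\upsilon^H$ times a Fourier coefficient of $a_y$ at $H-w^{-1}H$. So we may restrict to cosets of $\Lambda^w$ on which $|H-w^{-1}H|\le\eta\tau$.

On such a coset, only the inequalities for $w$-stable $I$ matter. To see this, put $h(I)=H_I-\tau T(n_I)-y_I$. If $i\in I$ and $j\notin I$ lie in the same cycle, strict concavity gives
$$h(I\setminus i)+h(I\cup j)>2h(I).$$
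So $h$ attains its maximum only at stable subsets.

Suppose $w$ has $p$ cycles, of lengths $k_1,\dots,k_p$. The slice is then the polytope $\mathcal P$ for these $p$ merged factors. Its volume is a polynomial $\operatorname{vol}(\tau T,y)$, independent of the coset. We normalise volume by the lattice of integer vectors of sum zero. The density of $\Lambda^w$ is then $n/\prod k_i$.

By (P), the term is negligible unless $\upsilon$ is trivial on $\Lambda^w$. This means that $\upsilon$ has product 1 on each cycle, or equivalently that $s$ has a fixed point. In that case, summing the Fourier coefficients over all cosets gives the mean of $a_y$ on the fixed locus. The constant term of (11) is therefore $n/\prod k_i$ times the mean of $\sum_ya_y(z)\operatorname{vol}(0,y)$ on that locus.

At a fixed point, the twisted representations are equal along each cycle. So $M_s(z)=\prod(-1)^{k_i-1}$ by Lemma 8. Merge each cycle into one factor $\sigma_i=\Pi_i^{\times k_i}$. Brion's volume formula then identifies $\sum_ya_y\operatorname{vol}(0,y)$ with this sign times $\operatorname{Tr}\mathcal M$, where
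$$\mathcal M(z)=\lim_{\lambda\to0}\sum_{Q\in S_p}\frac{M_Q(ze^\lambda)^{-1}M_Q(z)}{\prod_{k<p}(\lambda_{Q(k)}-\lambda_{Q(k+1)})}\tag{12}$$
is formed from $\sigma_1z_1\times\dots\times\sigma_pz_p$. It is invariant under scaling all the $z_i$ together. Its mean on the fixed locus is therefore its mean on $(S^1)^p$.

The proportion of admissible $\upsilon$ is $\prod|\Pi_i|^{-1}$, with one factor for each cycle. Counting permutations by their cycles gives the weight $1/(p!\prod k_i)$. Together these produce the coefficients in (10). It remains to identify the mean of $\operatorname{Tr}\mathcal M$ with the sum over fillings of weight $d$ and over trees.

**Step 4: triangularisation.** Keep the scalars $r_{\Pi_i,\Pi_j}$ fixed. Move the parameters $u$ of the rectangles slightly off the unit circle, so that their moduli increase in the chosen order. The operators $\tilde{\mathcal A}$ are regular and invertible near the unit circle. So the mean of $\operatorname{Tr}\mathcal M$ is continuous in this perturbation.

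By Lemma 7, we can now write
$$M_Q(z)=P_Q(z)\,\Delta_Q(z)\,P_1(z)^{-1}.$$
Here $\Delta_Q$ is diagonal in the basis of fillings. The matrix $P_Q$ is unitriangular for an order that depends on $Q$ but not on $z$.

In (12), the outer factors $P_1(ze^\lambda)$ and $P_1(z)^{-1}$ do not depend on $Q$. They only conjugate the limit. After removing them, each numerator has trace
$$\operatorname{Tr}\big(\Delta_Q(ze^\lambda)^{-1}P_Q(ze^\lambda)^{-1}P_Q(z)\Delta_Q(z)\big)=\operatorname{Tr}\big(\Delta_Q(ze^\lambda)^{-1}\Delta_Q(z)\big).$$

For a given filling, the entry of $\Delta_Q$ is a product of scalar functions $f_{ij}(z_i/z_j)$, over the pairs $i<j$ inverted by $Q$. For such a family, the limit (12) is
$$\sum_{\text{trees}}\ \prod_{\text{edges }ij}\frac{d\log f_{ij}}{d\log(z_i/z_j)}$$
by [Ar2, Cor. 7.3].

The ratios along the edges of a tree are independent coordinates on the torus. So each term averages to a product of winding numbers. By Lemma 8, identity (8) and our ordering of the moduli, the winding number of $f_{ij}$ is $\omega_{ij}$. The answer does not depend on the size of the perturbation, which we let tend to zero. ∎

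## 6. An integral deformation

### 6.1. The series $Z$

Given a multiset of rectangles, list it in order of shape and put
$$\mathcal H(t,x)=\sum_{(Y_i)}t^{-\sum_{i<j}\omega(Y_i,Y_j)}\,x^{\sum_i\operatorname{wt}Y_i},$$
summed over all ways of filling the rectangles with tableaux. This is a form of the Lascoux–Leclerc–Thibon polynomial.

Let $N$ run over the $\varphi$-stable finite multisets of pairs $(\mathcal L,a)$, and write $N_\Pi$ for the multiplicity of the orbit $\Pi$. Let $\mathcal H_{N,o}$ be formed from the rectangles of $N$ at $o$. Put
$$\mathcal Q(N)=\tfrac12\sum_{\Pi,\Pi'}N_\Pi N_{\Pi'}\,\chi(\nu_\Pi,\nu_{\Pi'})\min(a,a')$$
and
$$Z_1^+=\sum_N\frac{t^{\mathcal Q(N)}}{\prod_\Pi(t^{|\Pi|};t^{|\Pi|})_{N_\Pi}}\prod_{o\subset\Xi}\mathcal H_{N,o}(t^{|o|},x_o).$$
Here $(t;t)_k=\prod_{j=1}^k(1-t^j)$ and $x_{o,j}=\prod_{\zeta\in o}x_{\zeta,j}$. Define $Z_m^+$ in the same way for each $m$, and set
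$$Z_m(d)=\varepsilon_m(d)Z_m^+(d).$$
The shape of this series is suggested by Hua's formula for Kac polynomials.

**Lemma 10.** *The limit $\lim_{t\to1}(1-t)\log Z_1^+$ equals (10).*

*Proof.* Apply Euler's identity
$$\sum_{N\geq0}\frac{t^{\binom N2}y^N}{(t;t)_N}=\exp\sum_{k\geq1}\frac{(-1)^{k-1}y^k}{k(1-t^k)}$$
to each orbit $\Pi$. It gives
$$Z_1^+=\sum_p\frac1{p!}\sum_{(\Pi_i,k_i)}\sum_{\text{fillings}}x^{\text{weight}}\prod_i\frac{(-1)^{k_i-1}t^{e_i}}{k_i(1-t^{|\Pi_i|k_i})}\prod_{i<j}t^{-\omega_{ij}},$$
where the integer $e_i$ depends only on $\sigma_i$ and its filling.

Write $t^{-\omega_{ij}}=1+(t^{-\omega_{ij}}-1)$ and expand into a sum over graphs. This is Mayer's cluster expansion. The weight of a connected component depends only on the relative order of its labels. So the logarithm is the sum over connected graphs.

Each vertex has a simple pole at $t=1$, and each edge factor is $\omega_{ij}(1-t)+O((1-t)^2)$. Only trees survive in the limit, and they give (10). ∎

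### 6.2. Polynomiality

**Proposition 11.** *The coefficients of $(1-t)\operatorname{Log}Z$ are Laurent polynomials in $t$, with degree bounds independent of $m$. The series $Z$ is given by a universal construction from $C$. If $C$ is replaced in this construction by any integral series independent of $t$, then polynomiality still holds and the resulting series is integral.*

The proof has three steps.

**Step 1: a multinomial formula.** We show that there is a total order on tableaux, refining the order on shapes, such that
$$\mathcal H=\sum_{(n_Y)}\ \prod_R\begin{bmatrix}N_R\\(n_Y)_{Y\text{ of shape }R}\end{bmatrix}_{t^{-1}}t^{-\sum_{Y<Y'}\omega(Y,Y')n_Yn_{Y'}}\,x^{\sum n_Y\operatorname{wt}Y}.\tag{13}$$
Here $N_R$ is the multiplicity of the shape $R$, and the brackets are Gaussian multinomial coefficients. The argument is a loop exchange of the kind familiar from quantum minors and dimer models.

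Let $[Y]$ be the multiset of pairs (content, entry) of $Y$. The form $B$ in (9) is bilinear in these multisets. Hence
$$\mathsf x^{E}*\mathsf x^{E'}=t^{B(E,E')}\mathsf x^{E+E'}$$
defines an associative product. Up to a power of $t$ determined by the shapes, $\mathcal H$ is a specialisation of the ordered product of the elements $(\sum_{Y\text{ of shape }R}\mathsf x^{[Y]})^{*N_R}$. It therefore suffices to treat one shape, with $a$ columns.

Draw row $k$ of a tableau as a path in $\mathbb Z^2$. The path comes up the line $x=-k$, takes one step to the right at height $j$ for each entry $j$, and continues up the line $x=a-k$. Tableaux correspond to families of disjoint paths.

Consider a box of $Y$ whose step starts at $(x,j)$. Its contribution to $B(Y,Y')$ is the number of steps of $Y'$ arriving on that vertical line at height at most $j$, minus the number leaving it at height less than $j$. This is the indicator that $Y'$ visits $(x,j)$, minus the indicator that a path starts on that line. Therefore
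$$\omega(Y,Y')=\#\{\text{horizontal steps of }Y\text{ whose starting point is not on }Y'\}.$$
In particular $\omega(Y,Y)=0$.

Split each point $p$ into a black node $p^-$ and a white node $p^+$. Join $p^+$ to $p^-$, $(p+(1,0))^-$ and $(p+(0,1))^-$, by edges of types $0$, $H$ and $V$ respectively. This is the hexagonal lattice. A tableau gives a perfect matching of it, using type $0$ at the unvisited points. The number $\omega(Y,Y')$ counts the white nodes at which $(Y,Y')$ have types $(H,0)$.

Order the points by the sum of their coordinates, and then by the first coordinate. Let $\mathcal Y$ be the set of all tableaux with given edges at the white nodes before $p$, and suppose its members differ at $p$. The earlier edges determine whether $p$ is visited. So $\mathcal Y=\mathcal Y_H\sqcup\mathcal Y_V$, according to the type at $p^+$.

For $(Y,Y')\in\mathcal Y_H\times\mathcal Y_V$, exchange the two matchings along the cycle of their symmetric difference through $p^+$. This is a bijection onto $\mathcal Y_V\times\mathcal Y_H$ preserving $[Y]+[Y']$. We claim that it raises $\omega$ by one.

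The node $p^+$ is a lowest point of the cycle in the direction $(1,1)$, so it is a convex corner. The convex white corners are therefore those of types $(H,V)$, $(V,0)$ and $(0,H)$.

The nodes inside the cycle are matched among themselves, and each hexagon has three nodes of each colour. It follows that the cycle has equally many convex corners of each colour. Convex corners exceed concave ones by six in total, hence by three among the white nodes.

Let $n_{\alpha\beta}$ count the white nodes of types $(\alpha,\beta)$ on the cycle. Since the cycle closes up, $Y$ and $Y'$ use each type equally often along it. Hence
$$n_{HV}-n_{VH}=n_{V0}-n_{0V}=n_{0H}-n_{H0}.$$
These three differences sum to three. So $n_{0H}-n_{H0}=1$, which proves the claim.

The sums $\mathsf S_H,\mathsf S_V$ of $\mathsf x^{[Y]}$ over the two subsets thus satisfy
$$\mathsf S_V*\mathsf S_H=t^{-1}\,\mathsf S_H*\mathsf S_V.$$
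Apply the $q$-binomial theorem, and repeat inside each subset. This proves (13).

**Step 2: quadratic twists.** We prove an equivariant version of the admissibility theorem of Kontsevich–Soibelman [KoS]. The use of connected graphs follows Mellit [Me3].

Let $P$ be a finite $\varphi$-set. Take the following data on the monoid $\mathbb N^P$:

- a series $v$, supported on the generators and independent of $t$;
- a $\varphi$-invariant symmetric integral bilinear form $\kappa$ with even diagonal;
- a function $\mathcal Q'(N)=\frac12\kappa(N,N)+(\text{an invariant integral linear form})$;
- invariant sign characters $\varepsilon_m$ satisfying the identity of Lemma 2 on generators, with $\kappa$ in place of $\chi$.

Multiply the coefficient of $x^N$ in $\operatorname{Exp}(v/(1-t))_m$ by $\varepsilon_m(N)t^{\mathcal Q'(N)}$, and call the resulting series $\mathcal W$. We claim that $(1-t)\operatorname{Log}\mathcal W$ has Laurent polynomial coefficients, with degree bounds independent of $m$.

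Expand Exp as a sum, weighted by $1/r!$, over permutations $\sigma\in S_r$ and maps $y:\{1,\dots,r\}\to P$ with $y_{\sigma i}=\varphi^my_i$. By the sign identity, the corresponding term of $\mathcal W_m$ is
$$x^{\sum y_i}\prod_{\text{cycles }c}\frac{(\varepsilon v)_{m|c|}(y_c)\,t^{|c|\mathcal Q'(y_c)}}{1-t^{|c|}}\ \prod_O\big(\eta_Ot^{|O|}\big)^{\kappa_O}.$$
Here $O$ runs over the $\sigma$-orbits of unordered pairs $\{i,j\}$, and $\kappa_O=\kappa(y_i,y_j)$. The sign $\eta_O$ is $-1$ exactly when $\sigma^{|O|}$ exchanges $i$ and $j$.

Write each factor of the last product as $1+((\eta_Ot^{|O|})^{\kappa_O}-1)$, and expand into a sum over $\sigma$-stable graphs $\Gamma$. An orbit of $k$ connected components is the same as a single component for $(\sigma^k,\varphi^{km},t^k)$, counted with weight $1/k$. So $\operatorname{Log}\mathcal W$ is the sum over connected $\Gamma$.

Let $\mathsf C_1\to\mathsf C_0$ be the oriented chain complex of a connected $\Gamma$. The product of the edge factors is divisible by
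$$\prod_{O\subset\Gamma}(1-\eta_Ot^{|O|})=\det(1-t\sigma\mid\mathsf C_1).$$
The denominator is $\det(1-t\sigma\mid\mathsf C_0)$. The ratio of the two determinants is
$$\frac{\det(1-t\sigma\mid H_1(\Gamma))}{1-t}.$$
Only finitely many triples $(\sigma,y,\Gamma)$ occur for a given $N$, whatever $m$ is. This proves the claim.

**Step 3: $Z$ is a pushforward of such a twist.** For each $\zeta\in\Xi$ and each shape $R$, list the tableaux as $Y_0<Y_1<\cdots$. Put $l_j=\sum_{i\ge j}n_{Y_i}$, so that $l_0=N_R$.

The multinomial coefficient in (13) is the product of the binomials $\binom{l_{j-1}}{l_j}_{t^{-1}}$. For all $k,l\ge0$,
$$\binom kl_{t^{-1}}=t^{-l(k-l)}\sum_{l^++l^-=l}h_{l^+}\Big[\frac1{1-t}\Big]\,h_{l^-}\Big[\frac{-1}{1-t}\Big]\,t^{l^-(k-l+1)}.\tag{14}$$
Here $h_l[\pm1/(1-t)]$ is the coefficient of $y^l$ in $\operatorname{Exp}(\pm y/(1-t))$. Both sides of (14) vanish when $l>k$.

Take $P$ to consist of two kinds of generators:

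- the pairs $(\nu,a)$, with $v_m(\nu,a)=C_m(\nu)$;
- the symbols $(\zeta,R,j,\pm)$ for $j\ge1$, with $v_m=\pm1$. Their multiplicities are the $l_j^\pm$.

Let $\mathcal Q'$ be $\mathcal Q$ plus the sum, over $\zeta\in\Xi$, of the exponents of $t$ in (13) and (14). This makes sense because $\mathcal Q$ and the numbers $N_R$ depend only on the types. Let $\varepsilon_m(N)=\varepsilon_m\big(\sum N_{\nu,a}\,a\nu\big)$.

The difference $\mathcal Q'-\mathcal Q$ is a sum over $\zeta$ of one fixed quadratic polynomial with integer coefficients. Its polar form is thus the symmetrisation of an invariant integral bilinear form. So it is even on the diagonal, and on every pair $(y,\varphi^hy)$ with $\varphi^{2h}y=y$. The remaining part of $\kappa$ is $\chi(\nu,\nu')\min(a,a')$. Lemma 2 therefore supplies the sign hypothesis of Step 2.

Push $\mathcal W$ forward along $(l^+,l^-)\mapsto l^++l^-$. By (14), the result is supported on the submonoid where $l_0\ge l_1\ge\cdots$. On this submonoid, the total weight is a homomorphism to $D$ with finite fibres. It respects $\varepsilon_m$, because $\varepsilon_m(d)$ depends only on the sums $\sum_jd_{\zeta,j}$.

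By (13), the pushforward to $D$ is $Z$. Pushforward commutes with Log, so Step 2 gives polynomiality. Finally, every operation used here preserves integrality. ∎

**Theorem 12.** *We have $A=\big[(1-t)\operatorname{Log}Z\big]_{t=1}$.*

*Proof.* By Propositions 6 and 9 and Lemma 10, the series $(1-t)\log(\varepsilon G)_m$ and $(1-t)\log Z_m^+$ have the same limit at $t=1$. Since $\varepsilon_m$ is a character, the same holds for $G$ and $Z$. Now apply (1), using (4) and Proposition 11. ∎

*Example.* Take rank 2, trivial eigenvalues and $d$ supported on the entry $j=1$. Put $P_m=|\mathrm{Pic}^0_X(\mathbb F_{q^m})|$. Theorem 12 reads
$$A_m(d)=C_m(d)+(g-1)P_m^2+P_m.$$
This is the known unramified formula [Dr, Y3].

## 7. Proof of Theorem 1

We show by induction on the rank that the series $C$ is integral. Suppose this is known in ranks less than $n$.

Let $Z'$ be constructed from $C$ after setting its terms of rank at least $n$ to zero. By Proposition 11, $[(1-t)\operatorname{Log}Z']_{t=1}$ is integral. In rank $n$, the series $\operatorname{Log}Z$ and $\operatorname{Log}Z'$ differ only by the terms of $Z$ coming from a single irreducible local system of rank $n$. By Theorem 12 and (4), the series
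$$(m,d)\longmapsto\sum_{\nu\in D_m,\ |\nu|=n}C_m(\nu)\,\big|\mathcal K(\nu,d)^{\varphi^m}\big|\tag{15}$$
is therefore integral. Here $\mathcal K(\nu,d)$ is the set of ways to choose a one-column tableau for each Jordan block of the type $\nu$, with total weight $d$.

Let $d$ be a type. The set $\mathcal K(d,d)$ has one element. The set $\mathcal K(\nu,d)$ is empty unless each partition $(\nu_{\zeta,j})_j$ dominates $(d_{\zeta,j})_j$. So (15) is unitriangular with respect to the $\varphi$-invariant function $\sum_i\nu_i^2$. Tensoring with the permutation spaces $\mathbb C[\mathcal K(\nu,d)]$ preserves integrality. Descending induction on this function shows that $C$ is integral in rank $n$.

The type of $\mathcal R$ is $\varphi$-fixed, so $N_{\mathcal R}$ is a Lefschetz series. Let $\alpha_1,\dots,\alpha_{2g}$ be the Weil numbers of $X$. Then $P_m=\prod(1-\alpha_i^m)$ is a unit in the ring of Lefschetz series. Hence $N_{\mathcal R}(m)/P_m$ is also a Lefschetz series.

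The $\varphi^m$-fixed rank one local systems on $\bar X$ form a group of order $P_m$. This group acts by tensor product on the set counted by $N_{\mathcal R}(m)$. Taking determinants shows that every stabiliser is killed by $n_0$, so its order divides $n_0^{2g}$. Thus $n_0^{2g}N_{\mathcal R}(m)/P_m$ is an integer for every $m$.

By Lemma 3, the Lefschetz series $N_{\mathcal R}(m)/P_m$ is a finite sum, and its Weil numbers are algebraic integers. Its coefficients are integers by definition. ∎
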